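# Summing the generalized power series solutions of analytic differential equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every power series with real exponents that formally satisfies an algebraic or analytic ordinary differential equation is multisummable. We then construct a canonical sum along the positive axis, even when this direction is singular. The sum preserves reality and commutes with differentiation, analytic operations and composition. Finally, we show that all the real sums are definable in a single polynomially bounded o-minimal structure. In particular, every formal invariant curve of a real analytic vector field, not contained in the singular locus, is realized by a trajectory definable in this structure.

## 1. Results

Gontsov and Goryuchkina [GG1] bounded the coefficients of generalized power series $\varphi$ satisfying an equation $F(z,\varphi,\delta\varphi,\dots,\delta^m\varphi)=0$. We address the question behind such bounds: does the divergent series represent a distinguished actual solution, and how tame is that solution?

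We work at infinity, with $x=1/z$ and $\delta=x\,d/dx$. Let $\mathbb K$ be the field of series $f=\sum a_\gamma x^{-\gamma}$, with $a_\gamma\in\mathbb C$ and $\gamma\in\mathbb R$, in which only finitely many $\gamma$ below any given bound occur. Let $\deg f$ be the largest exponent of $x$ in $f$. Call $f$ *small* if $\deg f<0$, and put $f_{<\beta}=\sum_{\gamma<\beta}a_\gamma x^{-\gamma}$.

Let $\mathcal P_n=\mathbb C\{Y_1,\dots,Y_n\}[x^{\mathbb R}]$ be the ring of finite sums $\sum x^ap_a(Y)$ with $p_a$ convergent. A *formal trajectory* is a tuple $\hat Y\in\mathbb K^n$ of small series solving a system

$$\delta Y=\xi(x,Y),\qquad \xi\in\mathcal P_n^{\,n}.\tag{1}$$

Let $\mathbb D$ be the set of all $p(x,\hat Y)$, where $\hat Y$ is a formal trajectory of any length $n$ and $p\in\mathcal P_n$. By Lemma 1, $\mathbb D$ is a differential field, and each of its elements is a monomial times a coordinate of a formal trajectory. It contains every solution in $\mathbb K$ of a nonzero algebraic ODE, and every small solution of a nonzero analytic ODE. No nondegeneracy, nonresonance or Diophantine condition is imposed.

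**Theorem A.** *Every formal trajectory is multisummable in all directions outside a locally finite subset of $\mathbb R$. Its multisums solve (1).*

Multisummability is meant in the sense of Malgrange and Ramis, on the Riemann surface of the logarithm. The definition is in §3.

**Theorem B.** *There is a canonical embedding $S$ of the differential $\mathbb C$-algebra $\mathbb D$ into the germs of holomorphic functions on sectors around the positive axis, such that:*

1. *$Sf$ has asymptotic expansion $f$, and $Sx^a=x^a$;*
2. *$S\phi(f_1,\dots,f_p)=\phi(Sf_1,\dots,Sf_p)$ for convergent $\phi$ and small $f_i\in\mathbb D$;*
3. *$S(f\circ g)=Sf\circ Sg$ whenever $g\in\mathbb D$ has leading term $cx^a$ with $c,a>0$;*
4. *$Sf$ is real on the real axis if $f$ has real coefficients;*
5. *$S\hat Y$ is the multisum of a formal trajectory $\hat Y$ if the direction $0$ is nonsingular for it.*

Thus the sums of the real series in $\mathbb D$ form a Hardy field $\mathcal H$ that is closed under composition.

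**Theorem C.** *There is an o-minimal, model complete, polynomially bounded expansion $\mathfrak R$ of $\mathbb R_{\rm an}$ in which every germ in $\mathcal H$ is definable.*

Hence each real formal solution as above is the expansion of exactly one $\mathfrak R$-definable germ, and this germ solves the equation. Uniqueness follows from polynomial boundedness.

**Corollary D.** *Let $X$ be a real analytic vector field at $0\in\mathbb R^n$, and let $\hat c$ be a real formal invariant curve with $X(\hat c)\ne0$. Each half-branch of $\hat c$ has an $\mathfrak R$-definable trajectory of $X$ asymptotic to it.*

### Previous results

For Taylor series, Theorem A is due to Braaksma [Br], with another proof by Ramis and Sibuya [RaS]. For generalized power series solutions, the known results are Gevrey bounds on the coefficients [GG1] and convergence criteria [GG2].

Van den Dries and Speissegger [DS] proved o-minimality for the sums of series that are multisummable in the positive direction. Rolin, Servi and Speissegger [RSS2] extended that theory to real exponents, using a Tougeron-type definition that we do not compare with ours. These theorems take summability in the positive direction as a hypothesis.

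Rolin, Sanz and Schäfke [RSS1] obtained o-minimality for solutions of one-level systems under conditions on the eigenvalues and Stokes coefficients; see also [LSS] in dimension three. They showed too that different trajectories can generate incompatible o-minimal structures, and that a non-oscillating trajectory need not be definable in any.

In the generality of Corollary D, the best result was that of Le Gal and Sanz [LS], who found a subanalytically non-oscillating trajectory. They proposed extending their work to real exponents. For algebraic equations, Hardy field solutions exist by [vdH] and [ADH], but those constructions involve choices and address neither composition nor o-minimality.

To my knowledge Theorems A–C are new, and Theorem C and Corollary D are new already for Taylor series. The idea of obtaining real sums by averaging is Écalle's [EM]. Our average is related in spirit to his organic average, but it needs no growth estimates in the Borel plane. Theorem C uses the o-minimality criterion of Rolin and Servi [RoS].

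### Complex exponents cannot be allowed in general

Let $\kappa=1+i$. The series $\sum_{n\ge0}(-1)^nn!\,z^{(n+1)\kappa}$ solves

$$z^{\kappa+1}u'+\kappa u=\kappa z^\kappa.$$

With $w=z^\kappa$ this is Euler's equation $w^2u_w+u=w$. For $w>0$ its solutions are

$$\int_0^\infty \frac{e^{-t/w}}{1+t}\,dt+c\,e^{1/w},$$

and each turn around $w=0$ in a fixed sense adds the same number $\pm2\pi i$ to $c$. As $z\to0$ along a ray, $w$ spirals infinitely often around $0$. So no solution is even bounded along any ray.

## 2. Formal preliminaries

For a finite tuple $Z$ of small series, let $\langle Z\rangle\subset\mathbb K$ be the fraction field of the ring of all $p(x,Z)$. The symbol $\mathbf x$ denotes a finite list of negative powers of $x$.

Suppose $\phi$ is convergent and $x^b\phi(\mathbf x)$ is small. Then, after enlarging $\mathbf x$, this series equals $\psi(\mathbf x)$ with $\psi$ convergent and $\psi(0)=0$. Indeed, the monomials in $\mathbf x$ whose degree in $x$ is less than $-b$ generate a finitely generated monomial ideal. It suffices to adjoin $x^b$ times its generators.

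**Lemma 1.**

*(a) If $\delta Z_i\in\langle Z\rangle$ for all $i$, then $\langle Z\rangle\subset\mathbb D$.*

*(b) $\mathbb D$ is a differential field, closed under the operations in Theorem B. Any finitely many small elements of $\mathbb D$ are coordinates of one formal trajectory.*

*(c) Let $\varphi\in\mathbb K$ satisfy $F(1/x,\varphi,\dots,\delta^m\varphi)=0$ with $F\ne0$. If $F$ is a polynomial, or if $F$ is convergent and $\varphi$ is small, then $\varphi\in\mathbb D$.*

*Proof.* (a) Let $p(x,Z)=cx^a+\cdots$ be a common denominator of the $\delta Z_i$ and of a given $f\in\langle Z\rangle$. Write $Z=Z_{<2N}+x^{-N}U$. For large $N$, Taylor's formula and the remark above give

$$p(x,Z)=cx^a(1+\psi(\mathbf x,U)),\qquad \psi(0)=0.$$

So $(\mathbf x,U)$ is a formal trajectory and $f\in\mathbb D$.

(b) Formal trajectories can be concatenated, so (a) shows that $\mathbb D$ is a differential field. A small element $p(x,\hat Y)$ can be appended to $\hat Y$, since its derivative has the same form. This also gives closure under analytic functions.

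For composition, write $g=cx^a(1+\hat Z_1)$, where $\hat Z$ is a trajectory of $\delta Z=\zeta(x,Z)$. Then $W=\hat Y\circ g$ satisfies

$$\delta W=\Big(a+\frac{\zeta_1(x,Z)}{1+Z_1}\Big)\,\xi\big(cx^a(1+Z_1),W\big).\tag{2}$$

Hence $(\hat Z,\hat Y\circ g)$ is a formal trajectory.

(c) In the polynomial case, first multiply $\varphi$ by an integer power of $x$ to make it small. Take a relation with $m$ minimal. If all $\partial_{u_m}^jF$ vanished along $\varphi$, then by Taylor's formula so would all $\partial_{u_m}^jF|_{u_m=0}$. This would contradict minimality, or $F\neq0$ if $m=0$.

So, replacing $F$ by a derivative, we may assume that $\partial_{u_m}F\neq0$ along $\varphi$. Differentiate the equation and apply (a) to $(1/x,\varphi,\dots,\delta^m\varphi)$. ∎

A *phase* is a finite linear combination, possibly zero, of positive powers of $x$. The next lemma is a weak Hukuhara–Turrittin theorem.

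**Lemma 2.** *For $\hat A\in M_n(\mathbb K)$ there are phases $q_1,\dots,q_n$ and $P\in M_n(\mathbb C[x^{\mathbb R}])$ with $\det P\neq0$ such that*

$$P^{-1}\hat AP-P^{-1}\delta P=Q+\hat B,\qquad Q=\operatorname{diag}(\delta q_j),\quad \deg\hat B\le0 .$$

*Proof.* We first show that every operator $L=\delta^m+\sum_{i<m}a_i\delta^i$ over $\mathbb K$ with $m\ge2$ is reducible. An automorphism $\delta\mapsto\delta+a$ of $\mathbb K[\delta]$ makes $a_{m-1}=0$. Put $\kappa=\max_i\deg a_i/(m-i)$.

Suppose $\kappa\le0$. Then $L=L_0(\delta)+L'$, where $L_0$ has constant coefficients and $L'$ has small ones. Shift $\delta$ by a constant so that $0$ is a root of $L_0$ of least real part. Now $L_0(\delta)$ is invertible on small series, and $L'$ lowers degrees by a fixed amount. Iteration gives a solution $u=1+\text{small}$ of $Lu=0$, and hence the right factor $\delta-\delta u/u$.

Suppose $\kappa>0$. Write $x^{-m\kappa}L$ as a monic polynomial in $\partial=x^{-\kappa}\delta$. Its reduction modulo small series has no $T^{m-1}$ term and is not $T^m$. So the reduction is a product of two coprime nonconstant factors. Commutation with $\partial$ lowers degrees by at least $\kappa$, so each step of Hensel's iteration lowers the degree of the error by a fixed amount. Since $\mathbb K$ is complete, the factorization lifts.

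It follows that simple differential modules over $\mathbb K$ have dimension one, so some gauge transformation makes $\hat A$ triangular. A diagonal matrix of powers of $x$ then makes the off-diagonal entries small. Finally, truncate the gauge matrix far enough. ∎

From now through §5, fix a formal trajectory $\hat Y$ of (1) and apply Lemma 2 to $\hat A=\partial_Y\xi(x,\hat Y)$. The *levels* $k_1<\dots<k_l$ are the degrees of the nonzero $q_j$. If there are none, take the single level $1$. A direction $d$ is *singular* if $\lambda e^{ikd}<0$ for the leading term $\lambda x^k$ of some $q_j$. We write

$$\operatorname{Err}(y)=\delta y-\xi(x,y).$$

The next lemma is the estimate of [GG1] for our systems. Its proof uses essentially the same norm.

**Lemma 3.** *Put $k=k_1$ and $\|f\|_\rho=\sum|a_\gamma|\rho^\gamma/\Gamma(1+\gamma/k)$. Then $\|\hat Y\|_\rho<\infty$ for some $\rho>0$.*

*Proof.* On series of degree $\le0$ the norm is submultiplicative, since $\Gamma(1+a)\Gamma(1+b)\le\Gamma(1+a+b)$. Also $\|x^{-k'}\delta f\|_\rho\le k\rho^{k'}\|f\|_\rho$ for $k'\ge k$.

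Write $\hat Y=\hat Y_{<3M}+x^{-M}P\hat U$ with $M$ large. Then $\hat U$ is small and

$$(\delta-M-Q)\hat U=B_0\hat U+G(\mathbf x,\hat U).$$

Here $B_0$ is the constant term of $\hat B$. The series $G$ converges for small $\mathbf x$ and $|U|\le2$, and $G(0,U)=0$.

If $q_j=0$, the inverse of $\delta-M-\delta q_j$ has norm at most $1/M$. Otherwise its inverse is

$$-\sum_{i\ge0}\big((\delta q_j)^{-1}(\delta-M)\big)^i(\delta q_j)^{-1},$$

whose norm tends to $0$ with $\rho$.

So, for $M$ large, $\hat U$ is fixed by a map $\mathcal T$ such that $\|U\|_\rho\le1$ implies $\|\mathcal TU\|_\rho\le\frac12$ for all $\rho\le\rho_0$. Moreover $(\mathcal TU)_{<\beta}$ depends only on $U_{<\beta}$. The continuous function $\rho\mapsto\|\hat U_{<\beta}\|_\rho$ therefore omits the interval $(\frac12,1]$ on $[0,\rho_0]$. It vanishes at $0$, so it is at most $\frac12$ there. Let $\beta\to\infty$. ∎

## 3. Narrow sectors

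Let $\mathcal O_\theta$ be the ring of germs of holomorphic functions on sectors $\{|x|>R,\ |\arg x-\theta|<\epsilon\}$. These rings form a sheaf $\mathcal O$ on $\mathbb R$. A section over a non-open interval means a section defined near that interval.

In the following definitions, the estimates must hold on a single sector.

- $f\sim\hat f$ means $f-\hat f_{<\beta}=O(|x|^{-\beta})$ for all $\beta$.
- $f\in\mathcal N_k$ means $f=O(e^{-c|x|^k})$ for some $c>0$.
- $f\in\mathcal Z_k$ means $f=O(e^{-c|x|^k})$ for all $c>0$.
- $f$ is *subexponential* if $f=O(e^{c|x|})$ for all $c>0$.

Set $\mathcal N_{k_{l+1}}=0$. Following [MR], we call $\hat Y$ *multisummable in the direction $d$* if there are sections $y_i$ of $(\mathcal O/\mathcal N_{k_{i+1}})^n$ over $[d-\frac\pi{2k_i},d+\frac\pi{2k_i}]$, for $1\le i\le l$, with two properties. Each $y_{i+1}$ lifts $y_i$, and the local representatives $Y$ of $y_1$ satisfy

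$$|Y-\hat Y_{<\beta}|\le C^{1+\beta}\,\Gamma(1+\beta/k_1)\,|x|^{-\beta}\qquad(\beta\ge0).\tag{3}$$

The holomorphic function $y_l$ is the *multisum*. It is unique by the relative Watson lemma [MR], which says that for $k'>k$ the sheaf $\mathcal N_k/\mathcal N_{k'}$ has no nonzero section over a closed interval of length $\pi/k$.

Let $\mathcal V$ be the sheaf of actual solutions $Y\sim\hat Y$ of (1). A *solution modulo* $\mathcal N_k$ (or $\mathcal Z_k$) is a section of the quotient sheaf that is locally represented by elements of $\mathcal V$.

Fix $\theta$ and put $x=e^{i\theta+s}$, so that $\delta=d/ds$. Let $H_R$ be the Banach space of bounded continuous functions on

$$\Omega_R=\{s:\ |\operatorname{Im}s|\le\min(\epsilon,\alpha(\operatorname{Re}s-R))\}$$

that are holomorphic inside.

**Lemma 4.** *(a) Given finitely many nonzero phases $q$, take $0<\epsilon\ll\alpha\ll1$. Then each $\delta-\delta q$ has a right inverse on $H_R$ whose norm tends to $0$ as $R\to\infty$.*

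*(b) For every phase $q$, the operator $\delta-\delta q$ is surjective on subexponential germs.*

*Proof.* (a) Write $dq/ds=\lambda e^{\kappa s}(1+o(1))$. Choose a path in $\Omega_R$ starting at $s$, as follows.

- If $\operatorname{Re}\lambda<0$, go straight to the vertex $R$.
- If $\operatorname{Re}\lambda>0$, go horizontally to $+\infty$.
- If $\lambda\in\pm i\mathbb R_{>0}$, go right with slope $\mp\alpha$ until $\operatorname{Im}t=\mp\epsilon$, then horizontally to $+\infty$.

On each path, $d\operatorname{Re}q(t)\ge ce^{\kappa\operatorname{Re}t}|dt|$, with $c>0$ independent of $s$ and of large $R$. By Cauchy's theorem,

$$u(s)=-\int_{\rm path} e^{q(s)-q(t)}g(t)\,dt$$

is holomorphic and solves $(\delta-\delta q)u=g$. It satisfies $|u|\le c^{-1}e^{-\kappa R}\sup|g|$.

(b) If $\deg q<1$, including $q=0$, use the path to the vertex; the kernel is subexponential. Otherwise use the paths above. On a finite path the kernel has modulus at most $1$, and $\operatorname{Re}t\le\operatorname{Re}s$. On an infinite path it has modulus at most $\exp(-c'(e^{\operatorname{Re}t}-e^{\operatorname{Re}s}))$. In every case $u$ is subexponential if $g$ is. ∎

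**Lemma 5.** *If $A\in M_n(\mathcal O_\theta)$ and $A\sim\hat A$, then $\delta-A=W(\delta-Q)W^{-1}$, where $W^{\pm1}\in M_n(\mathcal O_\theta)$ have polynomial growth.*

*Proof.* The matrix $P$ transforms $\delta-A$ into $\delta-Q-B$ with $B$ bounded. Group the indices with equal $q_j$ into blocks. Let the subscripts d and o denote the block-diagonal and off-block parts. By Lemma 4(a), applied to the nonzero $q_i-q_j$, the equation

$$\delta X-[Q,X]=(B+BX)_{\rm o}-X(B+BX)_{\rm d}$$

can be solved by contraction, with $X$ off-block and $\|X\|\le\frac12$.

Then $1+X$ transforms the operator into $\delta-Q-B'$, where $B'=(B+BX)_{\rm d}$. Let $W'$ be a block-diagonal fundamental matrix of $\delta-B'$. It commutes with $Q$, and $W'^{\pm1}$ have polynomial growth by Gronwall's inequality. Take $W=P(1+X)W'$. ∎

**Lemma 6.** *Let $y\in\mathcal O_\theta^n$ satisfy $y\sim\hat Y$ and $\operatorname{Err}(y)=O(e^{-c|x|^k})$. For $0<c'<c$ there is $Y\in\mathcal V_\theta$ with $Y-y=O(e^{-c'|x|^k})$.*

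*Proof.* Choose $c''\in(c',c)$ such that $p=-c''(e^{-i\theta}x)^k$ differs from every $q_j$. Take $W$ from Lemma 5 for $A=\partial_Y\xi(x,y)$, and put $Y=y+e^pWu$. The equation becomes

$$(\delta-Q+\delta p)u=e^{-p}W^{-1}\big(N(e^pWu)-\operatorname{Err}(y)\big),$$

where $N(v)=O(|x|^C|v|^2)$. The right side is bounded and Lipschitz on the unit ball of $H_R^n$, uniformly for large $R$. Lemma 4(a) therefore gives a solution by contraction. ∎

**Proposition 7.** *(a) If $Y\ne Y'$ in $\mathcal V_\theta$, then $Y-Y'\in\mathcal N_{k_i}^n\setminus\mathcal Z_{k_i}^n$ for some $i$.*

*(b) Each $\mathcal V_\theta$ is nonempty, and its elements satisfy (3).*

*Proof.* (a) The difference is annihilated by $\delta-A$, where

$$A=\int_0^1\partial_Y\xi\big(x,Y'+t(Y-Y')\big)\,dt\sim\hat A.\tag{4}$$

So it equals $W\cdot(c_je^{q_j})_j$. It is flat on an open sector. Hence each $q_j$ with $c_j\ne0$ is nonzero, and its leading term has negative real part in the direction $\theta$. Let $k_i$ be the least degree of these phases.

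(b) Rotating $x$, assume $\theta=0$. Put $k=k_1$ and $\hat Y=\sum a_\gamma x^{-\gamma}$. For $|\arg x|\le\pi/3k$ define

$$g(x)=\int_0^{(\rho x)^k}e^{-t}\sum_\gamma\frac{a_\gamma\,(t^{1/k}/x)^\gamma}{\Gamma(1+\gamma/k)}\,dt .$$

Integrating only the terms $\gamma<\beta$, but along the whole ray, gives $\hat Y_{<\beta}$. Put $\tau=|t|^{1/k}/|x|$. The inequality $\tau^\gamma\le\rho^\gamma(\tau/\rho)^\beta$ holds both for $\tau\le\rho$, $\gamma\ge\beta$ and for $\tau\ge\rho$, $\gamma<\beta$. Therefore

$$|g-\hat Y_{<\beta}|\le\|\hat Y\|_\rho\,2^{1+\beta/k}\,\Gamma(1+\beta/k)\,(\rho|x|)^{-\beta}.$$

For large $r$, take $\beta=\epsilon r^k$ with $\epsilon$ small and fixed. Since $\Gamma(1+a)\le(1+a)^a$, we obtain $g-\hat Y_{<\beta}=O(2^{-\beta})$ for $|x|\ge r/2$. The same inequality, Lemma 3 and dominated convergence give $\sum_{\gamma<\beta}|a_\gamma|(r/2)^{-\gamma}\to0$.

So the series $\operatorname{Err}(\hat Y_{<\beta})$ converges absolutely at $|x|=r/2$, and the moduli of its terms sum to $O(r^C)$. Its degree is at most $C-\beta$, so it is $O(r^C2^{-\beta})$ at $|x|=r$. With Cauchy's estimate for $\delta(g-\hat Y_{<\beta})$, this gives $\operatorname{Err}(g)\in\mathcal N_k^n$.

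Lemma 6 now gives an element of $\mathcal V_0$ in $g+\mathcal N_k^n$. By (a), all of $\mathcal V_0$ lies in this coset. Adding an element of $\mathcal N_k^n$ preserves (3). ∎

## 4. Wide sectors at level one

The substitution $x\mapsto x^{1/k}$ preserves our class of systems and turns level $k$ into level $1$. So we now study level $1$.

Let $\mathcal X$ be the sheaf of germs of exponential type modulo $\mathcal Z_1$. Let $\mathcal F\subset\mathcal X$ consist of the subexponential classes. A section $f$ of $\mathcal X$ has the indicator

$$h_f(\theta)=\limsup_{r\to\infty}r^{-1}\log|f(re^{i\theta})|.$$

We apply the classical Phragmén–Lindelöf theory [Bo, Ch. 5] to local representatives. On an open interval, either $f=0$ and $h_f\equiv-\infty$, or $h_f$ is finite and continuous with $h_f''+h_f\ge0$ as a distribution. In the second case $|f|\le e^{(h_f+\epsilon)|x|}$ for large $|x|$, locally uniformly in the direction.

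Call an interval $J$ *short* if any two of its points are at distance less than $\pi$. For example, $(-\frac\pi2,\frac\pi2]$ is short. For each $j$ with $\deg q_j\le1$, let $\lambda_j$ be the coefficient of $x$ in $q_j$.

**Proposition 8.** *Let $J$ be short, and let $L=\delta-A$ with $A\in M_n(\mathcal F(J))$ and $A\sim\hat A$.*

*(a) The kernel of $L$ on $\mathcal X^n$ is a constant sheaf on $J$. It has a basis $(v_j)_{\deg q_j\le1}$ such that, near every point of $J$,*

$$h_{\sum c_jv_j}(\theta)=\max_{c_j\ne0}\operatorname{Re}(\lambda_je^{i\theta}).\tag{5}$$

*(b) For each $\lambda\in\mathbb C$, the operator $L$ is surjective on $e^{\lambda x}\mathcal F(J)^n$.*

*Proof.* (a) Let $u\in\mathcal O_\theta$ be of exponential type with $(\delta-\delta q)u\in\mathcal Z_1$. For $\omega>0$, apply Lemma 4(b) to the phase $q+\omega e^{-i\theta}x$. This gives $u=c_\omega e^q+u_\omega$ with $h_{u_\omega}(\theta)\le-\omega$.

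If $\deg q\le1$, then $c_\omega$ is eventually constant, so $u=ce^q$ in $\mathcal X$. If $\deg q>1$, then $c_\omega e^q$, being of exponential type on an open sector, lies in $\mathcal Z_1$; so $u=0$ in $\mathcal X$. By Lemma 5, the kernel is locally constant, and at every $\theta$ it has an *adapted* basis, meaning one that satisfies (5) near $\theta$.

We globalize by the usual splitting argument for Stokes filtrations. Write $a\preceq_\theta b$ if $\lambda_a=\lambda_b$ or $\operatorname{Re}((\lambda_a-\lambda_b)e^{i\theta})<0$. Suppose one basis is adapted at $\theta$. Another is then adapted exactly when the transition matrix $(c_{ab})$ is supported on $a\preceq_\theta b$.

Say that $a,b$ are *tied* at $\theta$ if $\operatorname{Re}((\lambda_a-\lambda_b)e^{i\theta})=0$. A pair with $\lambda_a\ne\lambda_b$ is tied at most once in $J$. Adaptedness propagates along intervals containing no such tie.

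Proceed from left to right. Suppose $(v_b)$ is adapted on $J\cap(-\infty,\theta)$, and let $w_b=\sum c_{ab}v_a$ be adapted at $\theta$. The matrix $(c_{ab})$ is supported on $a\preceq_{\theta'}b$ for $\theta'$ just below $\theta$. So it is block triangular, with the tie classes at $\theta$ as blocks. Its diagonal blocks define a new basis

$$v_b'=\sum_{a\text{ tied with }b}c_{ab}v_a.$$

Pairs tied at $\theta$ keep their order throughout $J\cap(-\infty,\theta)$, so this basis is still adapted there. Also, $v'_b-w_b$ is a combination of those $w_a$ with $\operatorname{Re}((\lambda_a-\lambda_b)e^{i\theta})<0$. So the basis is adapted at $\theta$ too. Finitely many such steps prove (a).

(b) Part (a) and Lemma 5 hold for any $\hat A$. Replacing $A$ by $A-\lambda x$, we may thus assume $\lambda=0$. By Lemmas 4(b) and 5, $L$ is a surjective map of sheaves on $\mathcal F^n$.

By (a), its kernel is $\bigoplus\mathbb C_{U_j}$. Here $U_j$ is the interior of $\{\theta:\operatorname{Re}(\lambda_je^{i\theta})\le0\}$, and $\mathbb C_{U_j}$ is the constant sheaf on $U_j$ extended by zero. Since $J$ is short, $J\setminus U_j$ is connected or empty. Hence $H^1(J,\mathbb C_{U_j})=0$, and $L$ is surjective on sections. ∎

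**Proposition 9.** *Let $\operatorname{Re}(\lambda e^{i\theta})<0$ on an open interval $J$. Let $y\in\mathcal F(J)^n$ satisfy $y\sim\hat Y$ and $\operatorname{Err}(y)\in e^{\lambda x}\mathcal F(J)^n$. Then $y+e^{\lambda x}\mathcal F(J)^n$ contains a solution modulo $\mathcal Z_1$.*

*Proof.* The interval $J$ is short. Put $L=\delta-\partial_Y\xi(x,y)$ and $y_1=y$. Using Proposition 8(b), define

$$y_{N+1}=y_N-u_N,\qquad Lu_N=\operatorname{Err}(y_N),\qquad u_N\in e^{N\lambda x}\mathcal F(J)^n.$$

Taylor's formula gives $\operatorname{Err}(y_{N+1})\in e^{(N+1)\lambda x}\mathcal F(J)^n$, so the induction continues.

Fix $\mu>0$ exceeding all $|\lambda_j|$. By (4) and (5), two elements of $\mathcal V_\theta$ whose difference has indicator below $-\mu$ at $\theta$ agree modulo $\mathcal Z_1$.

Take $N$ with $N\operatorname{Re}(\lambda e^{i\theta})<-\mu$. Lemma 6 gives $Y\in\mathcal V_\theta$ with $h_{Y-y_N}(\theta)<-\mu$. The class of $Y$ modulo $\mathcal Z_1$ does not depend on $Y$, $N$ or $\mu$. Both strict inequalities persist near $\theta$, so these classes form a section $y'$ on $J$. Taking $\mu>|\lambda|$ shows that $h_{y'-y}(\theta)\le\operatorname{Re}(\lambda e^{i\theta})$. ∎

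## 5. Balanced germs

Put

$$I=(-\tfrac\pi2,\tfrac\pi2),\qquad I^\pm=I\cup\{\pm\tfrac\pi2\},\qquad \mathcal E=\mathcal F(I),\qquad\mathcal E^\pm=\mathcal F(I^\pm)\subset\mathcal E.$$

For $f\in\mathcal E$, let $\operatorname{ord}f=-h_f(0)\in[0,\infty]$. It is infinite only for $f=0$. We need two facts.

- We have $\operatorname{ord}f\ge\omega$ if and only if $f\in e^{-\omega x}\mathcal E$. Indeed, $h_f\le0$ and trigonometric convexity give $h_f(\theta)\le h_f(0)\cos\theta$ on $I$.
- Every nonzero $f\in\mathcal E^\pm$ has order $0$. Indeed, $h_f\le0$ on an interval longer than $\pi$, while $h_f(\theta)+h_f(\theta+\pi)\ge0$. So $h_f$ vanishes somewhere in $I$, and the previous inequality forces $h_f(0)=0$.

Let $\hat{\mathcal E}$ be the completion of $\mathcal E$ with respect to the order. Let $\mathcal R^\pm\subset\hat{\mathcal E}$ be the closed subalgebra of sums

$$f=\sum_{\omega\ge0}e^{-\omega x}f^\pm_\omega,\qquad f_\omega^\pm\in\mathcal E^\pm,$$

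with finitely many $\omega$ below any bound. By the second fact, the coefficients are unique. We can therefore define

$$D^\pm f=\sum\omega\, e^{-\omega x}f_\omega^\pm.$$

These are continuous derivations that commute with $\delta$ and annihilate every $x^a$. On $\mathcal R^+\cap\mathcal R^-$ put $D=\frac12(D^++D^-)$, with values in $\hat{\mathcal E}$. Then

$$\operatorname{ord}f=\omega<\infty\quad\Longrightarrow\quad\operatorname{ord}(Df-\omega f)>\omega.\tag{6}$$

**Definition.** Let $f\in\mathcal O_0$ and $f\sim\hat f\in\mathbb K$. We call $f$ *$1$-balanced* if its class modulo $\mathcal Z_1$ extends to an element of $\mathcal E\cap\mathcal R^+\cap\mathcal R^-$ such that $f_0^\pm\sim\hat f$ on $I^\pm$ and $Df=0$. We call $f$ *$k$-balanced* if $f(x^{1/k})$ is $1$-balanced, and *balanced* if this holds for all $k>0$.

The extension is unique if it exists. For example, the two lateral Borel sums of $\sum n!\,x^{-n-1}$ differ by a multiple of $e^{-x}$, and the condition $Df=0$ selects their mean $e^{-x}\operatorname{Ei}(x)$.

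**Lemma 10.** *The balanced germs form a $\mathbb C$-algebra containing all $x^a$. This algebra is closed under conjugation $f\mapsto\overline{f(\bar x)}$ and under analytic functions of germs tending to $0$. It is also closed under composition with balanced germs whose leading term is $cx^a$ with $c,a>0$.*

*Proof.* The algebra property follows from the Leibniz rule. Conjugation exchanges the signs $+$ and $-$.

For an analytic function $\phi$, the Taylor series of $\phi(f)$ about $f_0^\pm$ converges in $\hat{\mathcal E}$. So $\phi(f)$ lies in $\mathcal R^\pm$, has constant coefficient $\phi(f_0^\pm)$, and satisfies

$$D^\pm\phi(f)=\sum_i\partial_i\phi(f)\,D^\pm f_i.\tag{7}$$

The substitution $x\mapsto cx$ only rescales $D^\pm$, and $x\mapsto x^a$ permutes the values of $k$. For composition it thus suffices to treat $1$-balanced germs $f$ and $g=x+o(x)$.

Composition with $g$ is well defined on $\mathcal E$, by Cauchy's estimates, and does not lower the order. Composition with $g_0^\pm$ preserves each space $e^{-\omega x}\mathcal E^\pm$, because $e^{-\omega(g_0^\pm-x)}$ is subexponential. So it commutes with $D^\pm$. The expansion

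$$f\circ g=\sum_j\frac1{j!}\,(f^{(j)}\circ g_0^\pm)\,(g-g_0^\pm)^j$$

shows that $f\circ g$ lies in $\mathcal R^\pm$, has constant coefficient $f_0^\pm\circ g_0^\pm$, and satisfies

$$D^\pm(f\circ g)=(D^\pm f)\circ g+(f'\circ g)\,D^\pm g.$$

Averaging over the two signs gives $D(f\circ g)=0$. ∎

**Proposition 11.** *Every solution $y_*$ modulo $\mathcal N_1$ on $\bar I$ lifts on $I$ to a $1$-balanced solution $y$ modulo $\mathcal Z_1$. If no $\lambda_j$ is a negative real number, the lift extends to $\bar I$.*

*Proof.* **Step 1: lateral lifts.** Let $J_\epsilon=(-\frac\pi2+2\epsilon,\frac\pi2+\epsilon)$ with $\epsilon$ small. Represent $y_*$ on $\bar J_\epsilon$ by finitely many solutions $Y_a$ on consecutive sectors. Put $\lambda=-ce^{-3i\epsilon/2}$, so that $\operatorname{Re}(\lambda e^{i\theta})<0$ on $\bar J_\epsilon$.

For small $c>0$, the functions $e^{-\lambda x}(Y_a-Y_{a+1})$ are exponentially small. Cauchy–Heine integrals write them as $G_a-G_{a+1}$, with $G_a$ bounded and holomorphic. The functions $Y_a-e^{\lambda x}G_a$ glue, and Proposition 9 applies to the result. So $y_*$ lifts to a solution modulo $\mathcal Z_1$ on $J_\epsilon$.

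The difference of two such lifts has negative indicator on $J_\epsilon\cap J_{\epsilon'}$. For small $\epsilon,\epsilon'$, none of the finitely many functions $\operatorname{Re}(\lambda_je^{i\theta})$ is negative on this whole interval. By (4) and (5), the lifts agree. They glue to a lift $y^+$ on $I^+$. Symmetrically, we obtain a lift $y^-$ on $I^-$.

**Step 2: expansions.** We claim that every solution $y$ modulo $\mathcal Z_1$ on $I$ that lifts $y_*$ lies in $(\mathcal R^\pm)^n$, with constant coefficient $y^\pm$. By symmetry we treat the sign $+$.

Let $\Lambda$ be the additive semigroup generated by the positive real numbers among the $-\lambda_j$. It has finitely many elements below any bound. Put $L=\delta-\partial_Y\xi(x,y^+)$, and let $(v_j)$ be the basis on $I^+$ from Proposition 8.

Suppose that $y=y^++w+r$ with $\operatorname{ord}r=\omega\in(0,\infty)$, where $w$ is a finite sum of terms in $e^{-\mu x}(\mathcal E^+)^n$ with $\mu\in\Lambda$ and $\mu<\omega$. Initially $w=0$.

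By Taylor's formula, $\operatorname{Err}(y^++w)$ lies in $(\mathcal R^+)^n$ and has its exponents in $\Lambda$. Also $\operatorname{Err}(y^++w)+Lr$ has order greater than $\omega$. Hence

$$Lr=g+r',\qquad g\in e^{-\omega x}(\mathcal E^+)^n,\qquad\operatorname{ord}r'>\omega,$$

and $g=0$ unless $\omega\in\Lambda$.

By Proposition 8(b) on $I^+$, write $g=Lu$ with $u\in e^{-\omega x}(\mathcal E^+)^n$, taking $u=0$ if $g=0$. By the same proposition on $I$, write $r'=Lr''$ with $\operatorname{ord}r''>\omega$. Then $r-u-r''=\sum c_jv_j$, and this sum has indicator at most $-\omega\cos\theta$ on $I$.

By (5), $c_j\ne0$ forces $\lambda_j$ to be real and at most $-\omega$. Moreover $v_j\in e^{\lambda_jx}(\mathcal E^+)^n$. So, up to a term of higher order, $r$ equals

$$u+\sum_{\lambda_j=-\omega}c_jv_j\in e^{-\omega x}(\mathcal E^+)^n.$$

This element is nonzero, so $\omega\in\Lambda$. Add it to $w$ and repeat. The process either stops or produces orders tending to infinity, which proves the claim.

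If $\Lambda$ is empty, this argument shows that $y^+=y^-$, and the proposition follows in that case.

**Step 3: balancing.** Start with any lift $y$ as in Step 2, and put $L_y=\delta-\partial_Y\xi(x,y)$. By (7), $L_y(Dy)=0$. Suppose that $Dy\ne0$. Its order $\omega$ is positive.

Choose $v\in\mathcal E^n$ with $\operatorname{ord}(v-Dy)>\omega$. Then $\operatorname{ord}L_yv>\omega$. By Proposition 8(b), we can change $v$ by a term of order greater than $\omega$ so that $L_yv=0$. By (5), $\omega$ is one of the finitely many numbers $-\operatorname{Re}\lambda_j$.

The error of $y-v/\omega$ has order at least $2\omega$. Proposition 9 therefore gives a new lift $y'$ with $\operatorname{ord}(y'-y+v/\omega)\ge2\omega$. By Step 2, (6) applies to $y'-y$. It shows that $D(y'-y)=-v$ up to order greater than $\omega$. Hence $\operatorname{ord}Dy'>\omega$. After finitely many such corrections we reach $Dy=0$. ∎

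**Proposition 12.** *The set $\mathcal V_0$ contains exactly one balanced element. If the direction $0$ is nonsingular, then $\hat Y$ is multisummable in that direction and this element is its multisum.*

*Proof.* Put $J_0=\mathbb R$ and $J_i=(-\frac\pi{2k_i},\frac\pi{2k_i})$. By Proposition 7, the local solutions define a solution $y_0$ modulo $\mathcal N_{k_1}$ on $J_0$.

Suppose that $y_{i-1}$ is a solution modulo $\mathcal N_{k_i}$ on $J_{i-1}\supset\bar J_i$. Proposition 11, applied after $x\mapsto x^{1/k_i}$, lifts it to a $k_i$-balanced solution $y_i$ modulo $\mathcal Z_{k_i}$ on $J_i$. By Proposition 7(a), the representatives of $y_i$ in $\mathcal V$ agree modulo $\mathcal N_{k_{i+1}}$. So the induction continues. It ends with an actual solution $Y=y_l$, which is $k_i$-balanced for every $i$.

Now let $k_i<k<k_{i+1}$, where $k_0=0$ and $k_{l+1}=\infty$. Then $y_i$ extends $Y$ modulo $\mathcal Z_k$ to $[-\frac\pi{2k},\frac\pi{2k}]$. So the coordinates of $Y(x^{1/k})$ lie in $\mathcal E^+\cap\mathcal E^-$, where both $D^\pm$ vanish. Thus $Y$ is balanced.

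If the direction $0$ is nonsingular, each lift $y_i$ extends to $\bar J_i$. Together with (3), this is multisummability.

For uniqueness, let $Y'\ne Y$ be another balanced element. By Proposition 7(a), after some substitution $x\mapsto x^{1/k_i}$ the difference has finite positive order. Then (6) contradicts $D(Y-Y')=0$. ∎

## 6. Proofs of Theorems A and B

Theorem A follows from Proposition 12 after the rotation $x\mapsto e^{id}x$, which preserves the class of systems.

For Theorem B, define

$$S\big(p(x,\hat Y)\big)=p(x,Y),$$

where $Y$ is the balanced solution attached to $\hat Y$. Concatenating trajectories concatenates their balanced solutions. So $S$ is well defined once we show that $p(x,\hat Y)=0$ implies $p(x,Y)=0$.

Let $\Theta\subset\mathbb R$ be a finitely generated group containing the exponents of $x$ in $p$ and $\xi$. The ring $\mathbb C\{Y\}[x^\Theta]$ is Noetherian. The ideal of its elements that vanish on $\hat Y$ is stable under $x\partial_x+\xi\cdot\partial_Y$. Hence a column $\mathbf p$ of generators of this ideal satisfies $(x\partial_x+\xi\cdot\partial_Y)\mathbf p=M\mathbf p$ for some matrix $M$ over the ring.

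By Lemma 10, both $(Y,\mathbf p(x,Y))$ and $(Y,0)$ are balanced solutions of

$$\delta Y=\xi(x,Y),\qquad\delta U=M(x,Y)U.$$

Both have the expansion $(\hat Y,0)$. By Proposition 12 they coincide, so $p(x,Y)=0$.

Thus $S$ is a well-defined homomorphism of differential algebras. Properties 1 and 5 are immediate, and property 1 gives injectivity. Property 2 follows by placing the $f_i$ in one trajectory.

For property 3, the pair $(S\hat Z,\,S\hat Y\circ Sg)$ solves the system formed by $\delta Z=\zeta(x,Z)$ and (2). It has the expansion $(\hat Z,\hat Y\circ g)$ and is balanced by Lemma 10. Uniqueness gives $S(\hat Y\circ g)=S\hat Y\circ Sg$, and properties 1 and 2 extend this to every $p(x,\hat Y)$.

Likewise, the conjugate of a balanced solution is the balanced solution of the conjugate system. This gives property 4. ∎

## 7. O-minimality

We use the following result [RoS, Theorem A], stated in terms of germs.

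**Theorem (Rolin–Servi).** *For $m,n\ge0$, let $\mathcal A_{m,n}$ be an $\mathbb R$-algebra of germs at $0$ of functions of $(u,v)\in[0,\infty)^m\times\mathbb R^n$ that are continuous, and $C^1$ in the interior. Assume the following.*

- *The algebras contain the coordinates and the positive powers of the $u_i$.*
- *Each germ has a representative whose germs at all nearby points belong to the family after recentring. A nonzero $u$-coordinate then becomes a $v$-variable.*
- *There are compatible injective homomorphisms $T$ into the formal series in which the exponents of $v$ are natural numbers and those of each $u_i$ lie in a well-ordered subset of $[0,\infty)$.*
- *The family is closed, compatibly with $T$, under the following operations: adding, permuting and rescaling variables; regarding a $v$-variable as a $u$-variable; setting $u_m=0$; ramifications $u_1\mapsto u_1^\alpha$; blow-up charts; composition in the $v$-variables; implicit functions in the $v$-variables; and division of $f$ by any monomial that divides $Tf$.*

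*Then the real field, expanded by the functions on compact boxes that belong locally to the family, is o-minimal, model complete and polynomially bounded.*

We construct such a family by testing functions along arcs. For $0<r<1$, let

$$\Delta_r=\{(u,v):\ 0<|u_i|<r,\ |\arg u_i|<r,\ |v_j|<r\}.$$

All bounds below are required on each $\Delta_{r'}$ with $r'<r$. An *arc* is a tuple $\eta\in\mathcal O_0^{m+n}$ that is real on the real axis, takes its values in some such $\Delta_{r'}$, and has an expansion $\hat\eta\in\mathbb K^{m+n}$ whose first $m$ entries are nonzero.

Define $\mathcal A_{m,n}(r)$ by induction on $m$. It consists of the holomorphic functions $f$ on $\Delta_r$ that are bounded in the above sense, are real at real points, and satisfy three conditions.

**(A1)** For each $i\le m$ there are functions $f_{i,\alpha}\in\mathcal A_{m-1,n}(r)$ of the variables other than $u_i$, for $\alpha\ge0$, such that only finitely many are nonzero below any bound and

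$$f-\sum_{\alpha<N}f_{i,\alpha}u_i^\alpha=O(|u_i|^N)\quad\text{for all }N.$$

**(A2)** If an arc $\eta$ has coordinates in $\mathcal H$, then $(\partial^\nu f)\circ\eta\in\mathcal H$ for every multi-index $\nu$.

**(A3)** For every arc $\eta$ there is a finite tuple $Z$ of small series such that all $(\partial^\nu f)\circ\eta$ have expansions in $\langle Z\rangle$, and each $\delta Z_j$ lies in the field $\langle Z\rangle(\delta\hat\eta)$.

Let $\mathcal A_{m,n}$ be the corresponding germs. We verify the hypotheses in six steps.

**1. Elementary properties.** Induction on $m$ shows that these sets are algebras. It also shows that they are stable under $\partial/\partial v_j$, adding variables, setting $v_j=0$, and recentring at real points of $[0,r)^m\times(-r,r)^n$.

Conditions (A2) and (A3) are preserved by composition with maps that send arcs to arcs and whose components satisfy these conditions. This follows from the chain rule; for (A3), concatenate the tuples $Z$.

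**2. Taylor series.** For $m=0$, let $Tf$ be the Taylor series. In general put $Tf=\sum_\alpha T(f_{i,\alpha})u_i^\alpha$. By (A1), $f$ differs by $O(|(u,v)|^N)$ from the finite part of $Tf$ of total degree below $N$.

This estimate characterizes $Tf$, as one sees by restricting to real rays. Hence $Tf$ is independent of $i$, its exponents in each $u_i$ are well ordered, and $T$ is a homomorphism. The same characterization gives compatibility with the substitutions in Step 4.

By recentring, $f$ extends continuously to the faces of the real box, and $f|_{u_i=0}=f_{i,0}$. The construction uses only (A1). So any function satisfying (A1) has an expansion along every arc.

Suppose $Tf=0$, and let $a$ be a real point of $\Delta_r$. By (A2), $f(a/x)$ is an element of $\mathcal H$ with zero expansion. So it vanishes for large $x$, and by analytic continuation at $x=1$. Hence $f=0$, and $T$ is injective.

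**3. Examples.** Real analytic functions of $v$ belong to the family. Condition (A2) follows from property 2 of Theorem B, and in (A3) we take $Z=\hat\eta-\lim\eta$.

For bounded $h=S(p(x,\hat Y))\in\mathcal H$, the function $h(1/u_1)$ also belongs to the family. Condition (A1) is its asymptotic expansion. Along arcs with nonzero limit, the analytic case applies.

If $\eta\to0$, then (A2) follows from property 3 of Theorem B. For (A3), write $g=1/\hat\eta=cx^a(1+\varepsilon)$ with $\varepsilon$ small, and take $Z=(\varepsilon,\hat Y\circ g)$. In particular, all positive powers of $u_1$ belong to the family.

**4. Substitutions.** Consider a map $\sigma(u',v')$ of the following form. Its first $m$ components are $u'^{\,a_i}w_i(v')$, with $0\ne a_i\in[0,\infty)^{m'}$, $w_i$ real analytic and $w_i(0)>0$. Its remaining components $\sigma_v$ lie in $\mathcal A_{m',n'}$ and vanish at $0$. This form covers all the changes of variables, ramifications, blow-up charts and compositions in the criterion.

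Let $f\in\mathcal A_{m,n}(r)$. Choose $r'$ such that the components of $\sigma$ lie in $\mathcal A_{m',n'}(r')$ and $\sigma(\Delta_{r'})\subset\Delta_{r''}$ for some $r''<r$. We prove $f\circ\sigma\in\mathcal A_{m',n'}(r')$ by induction on $m'$. By Step 1, only (A1) needs proof.

Fix a variable $u'_j$, and let $K=\{i:a_{ij}>0\}$. Iterating (A1) gives

$$f=\sum_{|\alpha|<N}f_{K,\alpha}u_K^\alpha+O(|u_K|^N).$$

Substitute $\sigma$, and expand each $f_{K,\alpha}$ by Taylor's formula in $v$ about $\sigma_v|_{u'_j=0}$. This expands $f\circ\sigma$ to any prescribed order in $u_j'$. The coefficients are polynomials in monomials, powers of the $w_i$, coefficients of $\sigma_v$, and the functions

$$(\partial_v^\nu f_{K,\alpha})\big((\sigma_i)_{i\le m,\,i\notin K},\ \sigma_v|_{u_j'=0}\big).$$

These last functions lie in $\mathcal A_{m'-1,n'}(r')$ by induction.

**5. Monomial division.** Suppose $v_1$ divides $Tf$. By Step 2, $f$ and all its coefficient functions vanish on $v_1=0$. Induction and the maximum principle in $v_1$ give (A1) for $f/v_1$.

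Along an arc whose $v_1$-coordinate has nonzero expansion, (A2) and (A3) follow from the quotient rule. Otherwise that coordinate is flat. By Cauchy's estimates, replacing it by $0$ changes no expansion; for an arc in $\mathcal H$ it is already $0$. On $v_1=0$, the derivatives of $f/v_1$ are constant multiples of derivatives of $f$. So both conditions hold in this case too.

Now suppose $u_1^\beta$ divides $Tf$. The quotient rule gives (A2) and (A3) for $f/u_1^\beta$. Step 2 gives $f_{1,\alpha}=0$ for $\alpha<\beta$, which yields boundedness and (A1) for $i=1$.

For $i\ne1$, each $f_{i,\alpha}/u_1^\beta$ belongs to the family by induction. Put $R_N=f-\sum_{\alpha<N}f_{i,\alpha}u_i^\alpha$. Choose $\epsilon>0$ such that $Tf$ has no $u_1$-exponent in $(\beta,\beta+\epsilon)$. Then

$$R_N=O(|u_i|^N),\qquad R_N/u_1^\beta=b_N+O(|u_1|^\epsilon),$$

where $b_N$ is independent of $u_1$.

Let $\tau=\frac r2|u_i|^{N/(\beta+\epsilon)}$. For $|u_1|\ge\tau$, use the first estimate. For $|u_1|\le\tau$, use the second to compare with the value at $u_1=\tau$. In both cases

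$$R_N/u_1^\beta=O\big(|u_i|^{N\epsilon/(\beta+\epsilon)}\big).$$

Since $\epsilon$ does not depend on $N$, this proves (A1).

**6. Implicit functions.** Let $f(0)=0$ and, after scaling, $\partial_{v_n}f(0)=1$. Shrink $r$ so that $|\partial_{v_n}f-1|\le\frac12$. Choose $r'<r$ so that $|f(\cdot,0)|\le r/8$ on $\Delta_{r'}$. By contraction, $f(\cdot,v_n)=0$ has a unique root $v_n=g$ in $|v_n|<r$. This root is holomorphic on $\Delta_{r'}$, real at real points, and bounded by $r/4$. We prove $g\in\mathcal A_{m,n-1}(r')$ by induction on $m$.

Fix $i\le m$. The function $f_{i,0}$ satisfies the same bounds, so its root $g_0$ belongs to the family by induction. Also $g-g_0=O(|u_i|^\epsilon)$ for some $\epsilon>0$. For small $u_i$, each step of the iteration

$$g_{j+1}=g_j-\frac{f(\cdot,g_j)}{\partial_{v_n}f_{i,0}(\cdot,g_0)}$$

improves the approximation to $g$ by a factor $O(|u_i|^\epsilon)$. Taylor's formula then expands $g$ in powers of $u_i$. The coefficients are polynomials in the functions $\partial_{v_n}^jf_{i,\alpha}(\cdot,g_0)$ and $1/\partial_{v_n}f_{i,0}(\cdot,g_0)$. By Step 4, this proves (A1).

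For any arc $\eta$, Step 2 now shows that $(\eta,g\circ\eta)$ is an arc. Let $Z$ be the tuple given by (A3) for $f$ along it. By implicit differentiation, the expansions of all derivatives of $g$ of positive order along $\eta$ lie in $\langle Z\rangle$.

Let $\psi$ be the expansion of $g\circ\eta$. By the chain rule, $\delta\psi\in\langle Z\rangle(\delta\hat\eta)$. Appending to $Z$ the series $\psi$ minus its constant term therefore proves (A3) for $g$.

Finally, let $\eta$ have coordinates in $\mathcal H$. Append to $Z$ a formal trajectory $\hat Y$ such that $\langle\hat Y\rangle$ contains the entries of $\hat\eta$. Lemma 1(a) then shows that $\psi\in\mathbb D$. By (A2) for $f$, the germ $f(\eta,S\psi)$ lies in $\mathcal H$. It is flat, because $S\psi-g\circ\eta$ is flat. Hence it vanishes, and uniqueness of the root gives

$$g\circ\eta=S\psi\in\mathcal H.$$

Implicit differentiation gives the rest of (A2).

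All the hypotheses of the criterion now hold. Let $\mathfrak R$ be the resulting structure. By Step 3, it defines the restricted analytic functions and all bounded germs in $\mathcal H$. Multiplying by powers of $x$ gives all of $\mathcal H$. This proves Theorem C. ∎

**Proof of Corollary D.** Permute the coordinates and parametrize the half-branch by $z=1/x>0$ so that $\hat c_1=\pm z^p$. Invariance and $X(\hat c)\neq0$ give $X_1(\hat c)\ne0$ and

$$\delta\hat c=\frac{\delta\hat c_1}{X_1(\hat c)}\,X(\hat c).$$

By Lemma 1(a), $\hat c\in\mathbb D^n$. By Theorem B, the real curve $S\hat c$ is asymptotic to $\hat c$ and satisfies the same equation, so it parametrizes a trajectory of $X$. It is definable by Theorem C. ∎
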